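\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Conjecture}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\com}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ww}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tv}{\mathsf{t}}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{The WDVV equation and the Yau-Zaslow conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Yau-Zaslow formula evaluates the reduced genus 0 Gromov-Witten
invariants of $K3$ surfaces in every curve class. For classes of
arbitrary divisibility, previous proofs rest either upon mirror symmetry
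or upon the Gromov-Witten/Pairs correspondence for 3-folds.

We give a short proof based on the WDVV equation for the universal
polarized $K3$ surface. Integrated over real 2-tori near a cusp of the
moduli space, the equation becomes an explicit quadratic recursion. The
primitive counts and the multiple cover rule both follow from the
recursion by elementary arguments.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

\subsection{Yau-Zaslow conjecture}
Consider a nonzero effective curve class $\beta$ on a complex projective
$K3$ surface $S$. A general deformation of $S$ contains no curves, so the
ordinary Gromov-Witten invariants in class $\beta$ are zero. Rational
curves are counted by the degree of the reduced virtual class
\cite{BL,MP},
$$R_{0,\beta}=\int_{[\Mbar_{0}(S,\beta)]^{red}}1\ \in\Q .$$
For a class of positive degree which is not effective, the moduli space
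is empty and $R_{0,\beta}=0$. The {\em BPS counts} $r_{0,\beta}$ are
obtained by inverting the relations
$$R_{0,\beta}=\sum_{k|\beta}\frac{1}{k^3}\,r_{0,\beta/k}\,,$$
where $k$ runs over the positive integers with $\beta/k\in H^2(S,\Z)$.
The largest such $k$ is the {\em divisibility} of $\beta$, and
$\beta^2=\ip{\beta}{\beta}$ is the {\em norm}. The prediction of Yau and
Zaslow \cite{YZ}, as formulated in \cite{KMPS}, makes two assertions.

\begin{Conjecture}\label{c1}
Effective classes of equal norm have equal BPS counts.
\end{Conjecture}

\begin{Conjecture}\label{c2}
The BPS count in norm $2h-2$ is the coefficient of $q^h$ in
$$\prod_{k=1}^\infty(1-q^k)^{-24}=1+24q+324q^2+3200q^3+\ldots\ .$$
\end{Conjecture}

The primitive case was settled by means of compactified Jacobians
\cite{Bea,Chen,FGS} and, in Gromov-Witten theory, by Bryan and Leung
\cite{BL}. Divisibility 2 was treated by Lee and Leung \cite{LL} and by
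Wu \cite{Wu}. The first proof for all classes is due to Klemm, Maulik,
Pandharipande, and Scheidegger \cite{KMPS}. Their argument combines the
geometry of the STU model, the modularity theorems of Borcherds and
Kudla-Millson, the toric mirror theorem, and the identities of
Klemm-Lerche-Mayr and Harvey-Moore. Pandharipande and Thomas \cite{PT}
obtained a second proof from the Gromov-Witten/Pairs correspondence as
part of their work on the Katz-Klemm-Vafa conjecture. The more general
multiple cover formulas recently proven by Oberdieck and Pandharipande
\cite{OP} also pass through stable pairs.

Our purpose is to give a simpler proof which stays within genus 0
Gromov-Witten theory.

\begin{Theorem}\label{yz}
Conjectures \ref{c1} and \ref{c2} are true for every projective $K3$
surface, with no restriction on the norm or the divisibility.
\end{Theorem}

\subsection{Lattice data}\label{data}
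We write the $K3$ lattice as
$$V=U_1\oplus U_2\oplus M,\qquad M=U\oplus E,\qquad
E=E_8(-1)\oplus E_8(-1).$$
Here $U_1$, $U_2$, and $U$ are hyperbolic planes with bases
$\{e_1,f_1\}$, $\{e_2,f_2\}$, and $\{W,F\}$. Each basis consists of two
isotropic vectors with pairing 1. Let
$$J=\Z f_1\oplus\Z f_2 .$$
Adding an element of $J$ to a vector of $M$ preserves the norm, but may
change the divisibility. A {\em root} is a vector of norm $-2$.

Realize $E_8(-1)$ as the set of vectors in $\Z^8\cup(\Z+\frac12)^8$ with
even coordinate sum, equipped with the negative of the standard form. The
vectors
\begin{align*}
\rho&=(0,1,2,3,4,5,6,23),\\
p_1&=(6,0,0,0,0,0,0,0),\\
p_2&=(0,12,-6,0,0,0,0,0)
\end{align*}
are pairwise orthogonal, $\rho^2=-620$, and the $p_j$ are divisible by 3.
A root of $E_8(-1)$ has either two nonzero coordinates, each $\pm1$, or
eight coordinates $\pm\frac12$. Hence no root is orthogonal to $\rho$.
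Define five pairwise orthogonal vectors of $M$,
$$L=50W+100F+(\rho,\rho),\qquad D_j=(p_j,p_j),\qquad u_j=(p_j,-p_j),$$
for $j=1,2$. The vector $L$ is primitive of positive norm and will be our
polarization. The {\em degree} of $\alpha\in V$ is
$\deg\alpha=\ip{\alpha}{L}$.

The quartic polynomial
$$P(a)=\ip{a}{D_1}\ip{a}{D_2}\ip{a}{u_1}\ip{a}{u_2}$$
depends only upon the $E$-component of $a\in M$. On the roots
$(\delta,0)$ and $(0,\delta)$ of $E$, it takes the value
$\ip{\delta}{p_1}^2\ip{\delta}{p_2}^2$, which is nonzero for
$\delta=(1,1,0,\dots,0)$. Therefore
$$C=\sum_{\delta\in E,\ \delta^2=-2}P(\delta)\ >\ 0 .$$
Finally, let $\cP\subset M$ be the set of vectors of positive degree of
the form
$$xW+yF+v,\qquad x,y\geq0,\quad 0\neq v\in E .$$

\subsection{The recursion}
As recalled in Section \ref{found}, the invariants $R_{0,\beta}$ are the
values of a function
$$R:V\setminus\{0\}\rightarrow\Q$$
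which depends only upon norm and divisibility. For $0\neq a\in M$, the
function $\gamma\mapsto R(a+\gamma)$ on $J$ is therefore periodic. Let
$\Av$ denote the mean value of a periodic function on $J$. For
$0\neq b\in U$ and $n\in\Z$, define a sum over ordered
pairs\footnote{Only finitely many terms are nonzero. By \eqref{supp}
below, both $a$ and $a'$ must be positive multiples of lattice vectors of
norm at least $-2$. Their $U$-components are bounded and not both zero,
which leaves finitely many choices.}
$$\mathsf S(b,n)=\sum_{\substack{a,a'\in\cP\\ a+a'=b}}
\ip{a}{a'}\,P(a)\,\Av_{\gamma\in J}\Big[R(a+\gamma)\,
R(a'+nf_1-\gamma)\Big].$$
All the geometry of the proof is contained in the following result.

\begin{Theorem}\label{rec}
Let $b=xW+yF$ be nonzero with $x,y\geq0$, and let $n\in\Z$. Then
$$\frac{C}{12}\,(x+y)\,R(b+nf_1)=\mathsf S(b,n).$$
\end{Theorem}

\subsection{Proof of Theorem \ref{yz}}
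The argument has three steps:
\begin{enumerate}
\item[(i)] On the locus of $L$-polarized $K3$ surfaces where $\beta$ is
algebraic, the WDVV equation expresses $R(\beta)$ times a classical
cohomology class as a sum of Noether-Lefschetz divisors. The coefficients
are quadratic in $R$. The relation is derived in Section \ref{univ}.
\item[(ii)] In Section \ref{tori}, we integrate the relation over a real
2-torus near the cusp determined by $J$. The Noether-Lefschetz conditions
are linear on the torus, so the intersections can be counted by hand. The
tori for different $\beta$ are homotopic, so the classical term is linear
in $\beta$. Theorem \ref{rec} results.
\item[(iii)] The recursion is solved in Section \ref{solve}. The case
$x=1$ yields the product formula for primitive classes. A comparison of
$b$ with the primitive class $b+f_1$ yields the multiple cover rule.
\end{enumerate}

Mirror symmetry, modular forms, degeneration formulas, and sheaf counting
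play no role, and the primitive case is not assumed. The results which we
quote are listed in Section \ref{found}. The only enumerative inputs are
the Aspinwall-Morrison formula and the 24 nodal fibers of an elliptic
$K3$ surface.

\subsection{Related work}
The idea of pushing the WDVV relation forward to the moduli of $K3$
surfaces is due to Pandharipande and Yin \cite{PY}, and Proposition
\ref{wdvv} is a form of their relation. They take the Yau-Zaslow formula
as known and draw conclusions about tautological classes. We read the
relation in the opposite direction, so we include a derivation in which
the invariants are left unknown. Lemma \ref{cyc} is the local form of the
Gromov-Witten/Noether-Lefschetz correspondence of Maulik and
Pandharipande \cite{MP}.

Step (iii) borrows an idea from Blomme's tropical proof of the multiple
cover formula for abelian surfaces \cite{Blo}, see also \cite{BC}: a
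divisible class is compared with a primitive class which differs from it
by a vanishing cycle, and the contributions are sorted by a greatest
common divisor. The intersection count in step (ii) is close to the
calculation by Bruinier and Freitag \cite{BrFr} of the Chern classes of
Heegner divisors near a 1-dimensional cusp. Equation \eqref{ode} for
primitive classes was found earlier from a genus 1 relation and the
symplectic sum formula, see \cite{LP}.

\section{The universal $K3$ surface}\label{univ}

\subsection{Foundations}\label{found}
We will use four standard results. Homology and cohomology are taken with
$\Q$-coefficients unless otherwise indicated.

\vspace{6pt}
\noindent{\bf (A) Deformation invariance.}
Let $\alpha\in\Pic(S)$ have positive degree with respect to an ample
class. If $\alpha^2\geq0$, then $\alpha$ is effective, and $R_{0,\alpha}$
is determined by the norm and the divisibility \cite[Section 2.3]{MP}. If
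$\alpha^2<0$, then
$$R_{0,\alpha}=\begin{cases}
1/k^3&\text{if $\alpha$ is $k$ times a root, $k>0$,}\\
0&\text{otherwise,}\end{cases}$$
by \cite[Lemma 2]{MP}. The first line is the Aspinwall-Morrison formula
for a $(-2)$-curve. In the second, $\alpha$ is not effective after
deformation.

These rules define the function $R$ on $V\setminus\{0\}$. We note that
\begin{equation}\label{supp}
R(\alpha)\neq0\ \Longrightarrow\ \alpha=k\alpha_0\ \text{ with }\
k\in\Z_{>0},\ \alpha_0\in V,\ \alpha_0^2\geq-2 .
\end{equation}

\vspace{6pt}
\noindent{\bf (B) Moduli.}
Let $\Omega$ be the 19-dimensional complex manifold of points
$[\omega]\in\proj(V\otimes\com)$ which satisfy
$$\ip{\omega}{\omega}=\ip{\omega}{L}=0,\qquad
\ip{\omega}{\overline\omega}>0,$$
and for which no root is orthogonal to both $\omega$ and $L$. By the
Torelli theorem and the surjectivity of the period map, $\Omega$ is the
moduli space of marked $K3$ surfaces on which $L$ is ample. Let $\Gamma$
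be the group of isometries of $V$ which fix $L$ and act trivially on
$V/3V$. Then $\Gamma$ acts freely on $\Omega$, and $\Omega/\Gamma$ is
nonsingular, quasi-projective, and carries a smooth projective universal
family. See \cite[Chapter 6]{Huy}.

\vspace{6pt}
\noindent{\bf (C) The reduced class.}
Let $S$ be the central fiber of a family of $K3$ surfaces over the germ
of a nonsingular curve. Suppose $\alpha\in\Pic(S)$ does not remain of
type $(1,1)$ to first order. Then the moduli space of stable maps to the
fibers in class $\alpha$ is $\Mbar_0(S,\alpha)$, and the ordinary virtual
class of the family is $[\Mbar_0(S,\alpha)]^{red}$. See
\cite[Section 3]{MP} and \cite[Sections 2.1-2.2]{KT}.

\vspace{6pt}
\noindent{\bf (D) Genus 0 axioms.}
The ordinary virtual classes of a nonsingular variety $X$ have the
following properties \cite{Beh}. The virtual class of $\Mbar_{0,n+1}(X)$
is the flat pull-back of the virtual class of $\Mbar_{0,n}(X)$, so the
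divisor equation holds for every class in $H^2(X)$. The virtual class of
$\Mbar_{0,3}(X,0)=X$ is $[X]$. The pull-back of a boundary point of
$\Mbar_{0,4}$ to $[\Mbar_{0,4}(X)]^{vir}$ is the image under gluing of
$$\Delta_X^!\big([\Mbar_{0,3}(X)]^{vir}\times[\Mbar_{0,3}(X)]^{vir}\big),$$
summed over the splittings of the curve class. The independence of the
choice of boundary point is the WDVV equation.

\subsection{Curves in the fibers}
We apply (D) to vertical curves in the 21-dimensional total space of the
universal family over $\Omega/\Gamma$.\footnote{The moduli spaces of
vertical maps are open in the moduli spaces of maps to a nonsingular
projective compactification, so \cite{Beh} applies.} In each degree, the
moduli space of $n$-pointed vertical maps is proper over the base and has
virtual dimension $18+n$. Since $H^1(\mathcal O)$ vanishes on a genus 0
curve, the virtual class agrees with the virtual class relative to the
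base, and so is compatible with base change \cite[Section 7]{BF}.

For a subgroup $G\subset\Gamma$, let
$$\pi:X\rightarrow B=\Omega/G$$
be the pull-back of the universal family. We regard the virtual classes
and the identities (D) in Borel-Moore homology \cite[Chapter 19]{Ful},
and pull them back along the covering $B\rightarrow\Omega/\Gamma$. The
class of a stable map to a fiber of $\pi$ is a $G$-orbit in $V$ and is
locally constant in moduli. In particular, each invariant vector
$\alpha\in V^G$ determines an open and closed substack
$\Mbar_{0,n}(X,\alpha)$.

For $\alpha\in V\setminus\Z L$, define the {\em Noether-Lefschetz
divisor}
$$\Omega_\alpha=\{\,[\omega]\in\Omega\ |\ \ip{\omega}{\alpha}=0\,\}.$$
The cotangent space of $\Omega$ at a surface $S$ is $H^{1,1}(S)/\com L$,
and the differential of the equation is the image of $\alpha$. Hence
$\Omega_\alpha$ is nonsingular, and $\Omega_\alpha$ is transverse to
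$\Omega_{\alpha'}$ whenever $L,\alpha,\alpha'$ are linearly independent.

If $\alpha\in V^G\setminus\Z L$ has positive degree, let
$B_\alpha=\Omega_\alpha/G$, and let
$$Z_\alpha=\mathrm{ev}_*[\Mbar_{0,1}(X,\alpha)]^{vir}\ \in\
H^{BM}_{38}\big(\pi^{-1}(B_\alpha)\big).$$

\begin{Lemma}\label{cyc}
Let $O\subset B$ be a small ball about a point of $B_\alpha$, and let
$\pi^{-1}(O)\cong O\times S$ be a smooth trivialization. Over $O$,
$$Z_\alpha=R(\alpha)\,[B_\alpha\cap O]\times\alpha .$$
\end{Lemma}

\begin{proof}
The class $[\Mbar_{0,0}(X,\alpha)]^{vir}$ and the manifold $B_\alpha$
both have dimension 18. The push-forward of the former is therefore,
over $O$, a multiple of $[B_\alpha\cap O]$. After base change to a
transverse curve, (C) shows the multiple is $R(\alpha)$.

By the K\"unneth formula, $Z_\alpha=[B_\alpha\cap O]\times\zeta$ for some
$\zeta\in H_2(S)$. The divisor equation gives
$\int_\zeta\eta=R(\alpha)\ip{\alpha}{\eta}$ for all $\eta\in H^2(S)$.
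\end{proof}

\subsection{The WDVV relation}
Assume now that $G$ fixes $D_1$ and $D_2$. The fibers of $\pi$ have no
odd cohomology, and $\pi^*$ is injective since $\pi_*c_2(T_\pi)=24$. The
Leray spectral sequence therefore gives an exact sequence
\begin{equation}\label{leray}
0\rightarrow H^2(B)\rightarrow H^2(X)\rightarrow
H^0(B,R^2\pi_*\Q)\rightarrow0,
\end{equation}
and similarly over every submanifold of $B$. So each $\beta\in V^G$ has a
lift $\ww\beta\in H^2(X)$. Fix lifts of $L$, $D_1$, and $D_2$, and define
$$\kappa(\beta)=\pi_*\big(\ww\beta\,\ww D_1\ww D_2\big)\ \in H^2(B).$$
Since $\ip{D_1}{D_2}=0$, the choice of $\ww\beta$ does not matter. Hence
$\kappa$ is linear on $V^G$.

Let $\beta\in V^G\setminus\Z L$ have degree $d>0$ and be orthogonal to
$D_1$ and $D_2$. To an ordered splitting $\beta=\alpha+\alpha'$ into
vectors of $V$ of positive degree, we attach the $\Q$-divisor
$$A_\alpha=\ip{\alpha}{\alpha'}\ip{\alpha}{D_1}\ip{\alpha}{D_2}\,
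R(\alpha)R(\alpha')\,[\Omega_\alpha\cap\Omega_\beta]$$
on $\Omega_\beta$. If $\ip{\alpha}{D_1}=0$, we set $A_\alpha=0$.
Otherwise, $L,\beta,\alpha$ are linearly independent, and the
intersection is transverse. We have $A_\alpha=A_{\alpha'}$. By the
properness of the moduli of maps, only finitely many $A_\alpha$ meet a
given compact set. The sum $\sum_\alpha A_\alpha$ is $G$-invariant and
descends to a divisor on $B_\beta$.

\begin{Proposition}\label{wdvv}
In $H^2(B_\beta)$, we have
$$-2\,R(\beta)\,\kappa(\beta)\big|_{B_\beta}
=\Big[\sum_\alpha A_\alpha\Big].$$
\end{Proposition}

\begin{proof}
Take the WDVV equation $(12|34)=(13|24)$ on $\Mbar_{0,4}(X,\beta)$,
insert $\ww D_1,\ww D_2,\ww L,\ww L$ at the four markings, and push
forward to
$$H^{BM}_{34}(B_\beta)\cong H^2(B_\beta).$$

Consider first the terms in which one side of the node has degree 0. If
marking 1 or 2 lies on the side of class $\beta$, the term vanishes by
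the divisor equation. The only other term occurs in $(12|34)$ and equals
$$d^2\,\pi_*\big(\ww D_1\ww D_2\cap Z_\beta\big).$$
By Lemma \ref{cyc}, the Poincar\'e dual of $Z_\beta$ in
$H^2(\pi^{-1}(B_\beta))$ restricts to $R(\beta)\beta$ on every fiber. By
\eqref{leray}, it differs from $R(\beta)\ww\beta$ by a class from the
base. So the term is $d^2R(\beta)\kappa(\beta)|_{B_\beta}$.

The remaining terms are indexed by the $G$-orbits of splittings
$\beta=\alpha+\alpha'$ with both degrees positive, where $\alpha$ is the
class of the side carrying marking 1. Each term is pushed forward from
the cover of $B$ defined by the stabilizer of $\alpha$, and we calculate
there. The divisor equation removes the four markings and produces the
factors
\begin{align*}
(12|34):&\qquad \phantom{-}\ip{\alpha}{D_1}\ip{\alpha}{D_2}\,
(\deg\alpha')^2,\\
(13|24):&\qquad {-\ip{\alpha}{D_1}}\ip{\alpha}{D_2}\,
\deg\alpha\,\deg\alpha' .
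\end{align*}
Hence the term vanishes if $\ip{\alpha}{D_1}=0$. Otherwise, the factor
multiplies $\pi_*(Z_\alpha\cdot Z_{\alpha'})$, where the product is the
refined intersection in $X$. Since $B_\alpha$ and $B_{\alpha'}$ are
transverse, the latter class lies in the top Borel-Moore homology of the
manifold $B_\alpha\cap B_{\alpha'}=B_\alpha\cap B_\beta$ and can be
determined locally. By Lemma \ref{cyc},
$$\pi_*(Z_\alpha\cdot Z_{\alpha'})=\ip{\alpha}{\alpha'}
R(\alpha)R(\alpha')\,[B_\alpha\cap B_\beta].$$

Since $\deg\alpha+\deg\alpha'=d$, the WDVV equation now reads
$$-d^2R(\beta)\,\kappa(\beta)\big|_{B_\beta}
=d\,\Big[\sum_\alpha\deg\alpha'\cdot A_\alpha\Big].$$
By the symmetry $A_\alpha=A_{\alpha'}$, we may replace $\deg\alpha'$ by
$d/2$.
\end{proof}

\section{Tori near a cusp}\label{tori}

\subsection{Positivity}
The coefficients of $L$ were chosen for the following property.

\begin{Lemma}\label{pos}
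Let $a=xW+yF+v\in M$ satisfy $a^2\geq-2$, $\,v\neq0$, and
$(x,y)\neq(0,0)$. Then $xy\geq0$, and $\deg a$ is nonzero with the sign
of $x+y$. Moreover, no root of $M$ has degree $0$.
\end{Lemma}

\begin{proof}
We have $2\leq -v^2\leq2xy+2$. Hence $xy\geq0$ and $-v^2\leq2(2x+y)^2$.
By the Cauchy-Schwarz inequality in $E$,
$$|\ip{v}{L}|\leq\sqrt{2480}\,|2x+y|<50\,|2x+y| .$$
Since $\deg a=50(2x+y)+\ip{v}{L}$, the first claim follows. The only
roots not covered are $\pm(W-F)$, of degree $\pm50$, and the roots of
$E$, whose degrees are nonzero by the choice of $\rho$.
\end{proof}

\subsection{Periods}
For $z\in M\otimes\R$ and $j\in\{1,2\}$, the {\em Eichler transvection}
$\tv_j(z)$ is the isometry of $V\otimes\R$ which fixes $f_1$, $f_2$, and
$e_{3-j}$, and acts by
$$e_j\mapsto e_j+z-\tfrac12z^2f_j\,,\qquad
a\mapsto a-\ip{a}{z}f_j\quad\text{for }a\in M .$$
We have $\tv_j(z)\tv_j(z')=\tv_j(z+z')$. If $\ip{z}{z'}=0$, then
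$\tv_1(z)$ and $\tv_2(z')$ commute.

From now on, $G\cong\Z^2$ is the group generated by $\tv_1(u_1)$ and
$\tv_2(u_2)$. It fixes $L$, $D_1$, $D_2$, and all of $U\oplus J$. Since
the $u_j$ are divisible by 3, $G$ lies in $\Gamma$.

Let $N>1$ be real, and let $w\in M\otimes\R$ be orthogonal to $L$ and
$u_2$. For $s=(s_1,s_2)\in\R^2$, define
$$\omega(s)=\tv_1(s_1u_1+w)\,\tv_2(s_2u_2)\,
\Big((e_1+Nf_1)+i\,(e_2+Nf_2)\Big).$$
Then $\omega(s)$ is isotropic, orthogonal to $L$, and has pairing $4N$
with its conjugate. For $a\in M$, we find
\begin{multline}\label{per}
\ip{\omega(s)}{a+n_1f_1+n_2f_2}=\\
\big(n_1+\ip{a}{w}+s_1\ip{a}{u_1}\big)
+i\,\big(n_2+s_2\ip{a}{u_2}\big).
\end{multline}

\begin{Lemma}\label{deep}
Let $\alpha\in V$ be orthogonal to $\omega(s)$. If $\alpha^2\geq-2$ and
$(\deg\alpha)^2<2N-2$, then $\alpha\in M\oplus J$.
\end{Lemma}

\begin{proof}
The transvections in the definition of $\omega(s)$ fix $f_1$, $f_2$, and
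$L$. Their inverses carry $\alpha$ to a real vector orthogonal to both
$e_j+Nf_j$, hence of the form
$$k_1(e_1-Nf_1)+k_2(e_2-Nf_2)+z,\qquad z\in M\otimes\R,$$
with $k_j=\ip{\alpha}{f_j}\in\Z$ and $\ip{z}{L}=\deg\alpha$. Since $M$
has signature $(1,17)$, we have $z^2\leq\ip{z}{L}^2/\ip{L}{L}<2N-2$.
Therefore
$$-2\leq\alpha^2<-2N(k_1^2+k_2^2)+2N-2,$$
which forces $k_1=k_2=0$.
\end{proof}

By Lemma \ref{deep}, a root orthogonal to $\omega(s)$ and $L$ would lie
in $M\oplus J$ and project to a root of $M$ of degree 0. There are none
by Lemma \ref{pos}, so $[\omega(s)]\in\Omega$. Translation of $s$ by
$\Z^2$ corresponds to the action of $G$. We obtain a smooth map
$$\phi_{N,w}:T=\R^2/\Z^2\rightarrow B .$$
The parameters $(N,w)$ range over a convex set, so all the maps
$\phi_{N,w}$ are homotopic. The linear function
$$\ell:V^G\rightarrow\Q,\qquad
\ell(\beta)=-2\int_T\phi_{N,w}^*\,\kappa(\beta)$$
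is therefore {\em independent} of $N$ and $w$.

\subsection{Noether-Lefschetz numbers}
We now intersect the tori with the divisor of Proposition \ref{wdvv}.

\begin{Proposition}\label{nl}
Let $b\in U$ have positive degree, and let $n\in\Z$. Then
$$\ell(b+nf_1)\,R(b+nf_1)=\mathsf S(b,n).$$
\end{Proposition}

\begin{proof}
Let $\beta=b+nf_1$, and let $d=\deg\beta$. Choose $N$ with $2N-2>d^2$.
Since $b$, $L$, and $u_2$ are linearly independent, we can choose $w$
with $\ip{b}{w}=-n$. By \eqref{per}, $\phi_{N,w}$ maps $T$ into
$B_\beta$. By Proposition \ref{wdvv}, $\ell(\beta)R(\beta)$ is the
intersection number of $T$ with $\sum_\alpha A_\alpha$ in $B_\beta$.

If a nonzero $A_\alpha$ contains a point $[\omega(s)]$, then
$\alpha\in M\oplus J$ by \eqref{supp} and Lemma \ref{deep}. So only the
splittings
$$\alpha=a+\gamma,\qquad\alpha'=a'+nf_1-\gamma$$
contribute, where $\gamma\in J$ and $b=a+a'$ is a splitting in $M$ with
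both degrees positive. Fix $a$, and let $c_j=\ip{a}{u_j}$. The group $G$
acts on $a+J$ through translation by the multiples of $c_1f_1$ and
$c_2f_2$. We claim the $G$-invariant divisor
$\sum_{\gamma}A_{a+\gamma}$ has intersection number
\begin{equation}\label{num}
c_1c_2\cdot\ip{a}{a'}\ip{a}{D_1}\ip{a}{D_2}\,
\Av_{\gamma\in J}\Big[R(a+\gamma)\,R(a'+nf_1-\gamma)\Big]
\end{equation}
with $T$. The component indexed by $\gamma$ has the holomorphic equation
$$\ip{\omega}{a+\gamma}\,/\,\ip{\omega}{f_1}=0 .$$
Since $\ip{\omega(s)}{f_1}=1$, the left side pulls back to the affine
function \eqref{per} of $s$.

\vspace{6pt}
\noindent{\bf Case $c_1c_2\neq0$.}
For each $\gamma$, the function \eqref{per} has a single zero in $\R^2$.
The zero is nondegenerate with the sign of $c_1c_2$. The $\gamma$ for
which the zero lies in $[0,1)^2$ form a system of representatives for the
$|c_1c_2|$ cosets of $\Z c_1f_1\oplus\Z c_2f_2$ in $J$. The coefficient
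of $A_{a+\gamma}$ is constant on each coset. Summing gives \eqref{num}.

\vspace{6pt}
\noindent{\bf Case $c_1c_2=0$.}
Deform all the equations simultaneously to
$$\ip{\omega}{a+\gamma}\,/\,\ip{\omega}{f_1}=\epsilon,\qquad
\epsilon\in\com .$$
The resulting family of divisors is $G$-invariant. It is locally finite
near the torus, where $\ip{\omega}{f_2}/\ip{\omega}{f_1}$ is close to
$i$. As $s$ and $\gamma$ vary, either the real or the imaginary part of
\eqref{per} stays in a discrete set. So the deformed divisor misses the
torus for general $\epsilon$, and the intersection number is 0, in
agreement with \eqref{num}.

\vspace{6pt}
The number \eqref{num} is the summand in the definition of
$\mathsf S(b,n)$. If it is nonzero, then $a$ and $a'$ have nonzero
$E$-components and, by \eqref{supp}, are positive multiples of vectors of
$M$ of norm at least $-2$. By Lemma \ref{pos}, both lie in $\cP$.
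\end{proof}

\subsection{Proof of Theorem \ref{rec}}
Only the function $\ell$ on $U\oplus\Z f_1$ remains to be found. We
determine it from two cases of Proposition \ref{nl}.

The root $W-F$ has positive degree and is not a sum of elements of $\cP$.
Since $R(W-F+nf_1)=1$, we find $\ell(W-F+nf_1)=0$ for all $n$. Hence
$$\ell(f_1)=0,\qquad\ell(W)=\ell(F).$$

Next, take $b=F$. Up to order, a splitting in $\cP$ has the form
$v+(F-v)$ with $v\in E$. The vector $F-v$ is primitive of norm $v^2$, so
the term vanishes unless $v$ is a root. By Lemma \ref{pos}, every root
$v$ of positive degree occurs, and it contributes $2P(v)$ in each order.
Exactly one of $\pm v$ has positive degree, so
$$\ell(F)\,R(F)=2C .$$

To evaluate $R(F)$, we use the fiber class of an elliptic $K3$ surface
with 24 irreducible nodal fibers. The genus 0 stable maps are the
normalizations of these fibers. Each is an immersion with normal bundle
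$\mathcal O(-2)$ and has no automorphisms, so the moduli space consists
of 24 reduced points. Therefore $R(F)=24$, and
$$\ell(xW+yF+nf_1)=\frac{C}{12}\,(x+y).$$
Theorem \ref{rec} now follows from Proposition \ref{nl}. \qed

\section{Solution of the recursion}\label{solve}

\subsection{Primitive classes}
Let $r_h$ be the value of $R$ on primitive vectors of norm $2h-2$. By
(A), $r_0=1$ and $r_h=0$ for $h<0$.

\begin{Proposition}\label{prim}
We have
$$\sum_{h\geq0}r_h\,q^h=\prod_{k=1}^\infty(1-q^k)^{-24}.$$
\end{Proposition}

\begin{proof}
Apply Theorem \ref{rec} with $n=0$ and $b=W+(h-1)F$ for $h\geq1$. The
left side is $\frac{C}{12}\,h\,r_h$.

In every splitting of $b$, exactly one summand has $W$-coefficient 0.
The terms of $\mathsf S(b,0)$ are symmetric in $a$ and $a'$, so we may
take that summand to be $a$ and double the result. Then $a^2<0$. By (A),
the term vanishes unless
$$a=k(jF+\delta),\qquad k\geq1,\quad j\geq0,$$
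for a root $\delta\in E$, which must have positive degree if $j=0$. Set
$l=j+k$. We have
$$\ip{a}{a'}=k(k+l),\qquad P(a)=k^4P(\delta),\qquad
(a')^2=2(h-kl)-2 .$$
Conversely, by Lemma \ref{pos}, all such $k,j,\delta$ with $kl\leq h$
define splittings in $\cP$.

The vectors $a'-\gamma$ are all primitive, so $R(a'-\gamma)=r_{h-kl}$. By
(A), $R(a+\gamma)$ is $k^{-3}$ for $\gamma\in kJ$ and 0 otherwise. The
mean value of the product is $k^{-5}r_{h-kl}$, and the term equals
$$(k+l)\,P(\delta)\,r_{h-kl}\,.$$
The sum over $\delta$ is $C(k+l)\,r_{h-kl}$ if $l>k$, and
$Ck\,r_{h-kl}$ if $l=k$. After division by $C>0$, we obtain
\begin{equation}\label{ode}
h\,r_h=24\sum_{k,l\geq1}k\;r_{h-kl}\,.
\end{equation}
Equivalently,
$$q\frac{d}{dq}\log\sum_{h\geq0}r_h\,q^h
=24\sum_{k\geq1}\frac{k\,q^k}{1-q^k}\,.$$
Since $r_0=1$, the product formula follows.
\end{proof}

\subsection{Multiple covers}
For a vector $\alpha\in V$ of norm $2h-2$, primitive or not, write
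$r(\alpha)=r_h$.

\begin{Proposition}\label{mcf}
For every nonzero $\alpha\in V$,
\begin{equation}\label{mc}
R(\alpha)=\sum_{k|\alpha}\frac{1}{k^3}\,r(\alpha/k).
\end{equation}
\end{Proposition}

\begin{proof}
In negative norm, \eqref{mc} is a restatement of (A). We proceed by
induction on the norm. Let $\alpha^2\geq0$, and assume \eqref{mc} for all
vectors of smaller norm.

Let $b=xW+yF$ be any nonzero vector with $x,y\geq0$ and
$b^2\leq\alpha^2$. If $b=a+a'$ is a splitting in $\cP$, then $a$ and $a'$
have norm at most $2xy-2<\alpha^2$. By induction,
$$R(a+\gamma)=\sum_{k|a,\ \gamma\in kJ}\frac{1}{k^3}\,r(a/k)$$
for all $\gamma\in J$, and similarly for $a'$. We substitute these
formulas in $\mathsf S(b,n)$, write $a=kz$ and $a'=k'z'$ with
$z,z'\in\cP$, and make two observations:
\begin{enumerate}
\item[(i)] Since $b$ is orthogonal to $u_1$ and $u_2$, the weight
$\ip{a}{a'}P(a)$ equals
$$Q(a,a')=\ip{a}{a'}\ip{a}{D_1}\ip{a}{D_2}\ip{a'}{u_1}\ip{a'}{u_2}.$$
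The polynomial $Q$ is homogeneous of degree 3 in each argument, so
$(kk')^{-3}Q(a,a')=Q(z,z')$.
\item[(ii)] By the Chinese remainder theorem, the set
$kJ\cap(nf_1+k'J)$ has density $\lcm(k,k')^{-2}$ in $J$ if $\gcd(k,k')$
divides $n$, and is empty otherwise.
\end{enumerate}
Therefore $\mathsf S(b,n)=\sum_{g|n}\Sigma_g(b)$, where
$$\Sigma_g(b)=\sum_{\substack{k,k'\geq1\\ \gcd(k,k')=g}}\ \
\sum_{\substack{z,z'\in\cP\\ kz+k'z'=b}}
\frac{Q(z,z')\,r(z)\,r(z')}{\lcm(k,k')^2}\,.$$
The sum is empty unless $g$ divides $b$. If $g$ divides $b$, then
replacing $(k,k')$ by $(k/g,k'/g)$ shows
$\Sigma_g(b)=g^{-2}\,\Sigma_1(b/g)$.

The class $b+f_1$ is primitive of norm $b^2$. So the cases $n=1$ and
$n=0$ of Theorem \ref{rec} become
$$\ell(b)\,r(b)=\Sigma_1(b)\qquad\text{and}\qquad
\ell(b)\,R(b)=\sum_{g|b}\frac{1}{g^2}\,\Sigma_1(b/g),$$
where $\ell(b)=\frac{C}{12}(x+y)$. The first equation holds also for each
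$b/g$, since $(b/g)^2\leq b^2$. Substituting in the second,
$$\ell(b)\,R(b)=\sum_{g|b}\frac{1}{g^2}\,\ell(b/g)\,r(b/g)
=\ell(b)\sum_{g|b}\frac{1}{g^3}\,r(b/g).$$
As $\ell(b)>0$, formula \eqref{mc} holds for $b$.

If $\alpha$ has divisibility $m$, then $\alpha^2=2m^2j$ for an integer
$j\geq0$. The vector $b=m(W+jF)$ has the same norm and divisibility, so
\eqref{mc} holds for $\alpha$.
\end{proof}

\subsection{Proof of the Yau-Zaslow conjecture}
Let $\beta$ be a nonzero effective class of norm $2h-2$. By Proposition
\ref{mcf}, the numbers $r(\beta/k)$ solve the triangular system which
defines the BPS counts. Hence $r_{0,\beta}=r_h$, which is Conjecture
\ref{c1}. Conjecture \ref{c2} is then Proposition \ref{prim}. The proof
of Theorem \ref{yz} is complete. \qed

\subsection{An example}
The recursion is overdetermined, so it can be tested. Let $b=2W+2F$. A
direct calculation shows the sum of $P$ over the vectors of norm $-4$ in
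$E$ is $-24C$. Using $r_4=25650$ and $R(2F)=27$, we find the following
contributions to $\mathsf S(b,n)/2C$.

\vspace{8pt}
\begin{center}
\begin{tabular}{l|r|r}
$U$-components of $\{a,a'\}$ & $n=1$ & $n=0$\\ \hline
$\{0,\ 2W+2F\}$ & $25650+48$ & $25650+54$\\
$\{F,\ 2W+F\}$ & $1296$ & $1296$\\
$\{W,\ W+2F\}$ & $1296$ & $1296$\\
$\{2F,\ 2W\}$ & $6$ & $6+\frac34$\\
$\{W+F,\ W+F\}$ & $1152-72$ & $1152-72$
\end{tabular}
\end{center}
\vspace{8pt}

\noindent By Theorem \ref{rec}, $R(b+nf_1)$ is 6 times the column sum:
$$R(b+f_1)=176256,\qquad R(b)=176256+\frac{324}{8}\,.$$
The first number agrees with the value of $r_5$ given by Proposition
\ref{prim}. The second agrees with Gathmann's calculation \cite{Gat} for
twice the polarization on a double plane.

\end{document}
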